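\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{COR}[THM]{Corollary}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\up}[1]{\lceil #1 \rceil}
\newcommand{\dn}[1]{\lfloor #1 \rfloor}

\title{From amalgamation to a Ramsey expansion\\ of finite lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove that finite lattices with linear extensions form a Ramsey class, where embeddings preserve both meets and joins.
  It follows that the small Ramsey degree of a finite lattice is the number of its linear extensions, and that the
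  universal minimal flow of the automorphism group of the random lattice is the space of its linear extensions.
  Part of the proof resembles the idea, used by Ma\v sulovi\'c and Zucker to relate Ramsey degrees to amalgamation,
  of coloring an embedding by the way it extends. We isolate a family of such colorings for lattices, show that they
  can be made constant, and show that every coloring reduces to one of them.
  Earlier results covered posets, semilattices and distributive lattices, and colorings of points in arbitrary finite lattices.
\end{abstract}

\section{Introduction}

Lattices have been part of structural Ramsey theory from the start: the theorem of Graham and Rothschild~\cite{GR} is a
Ramsey theorem for finite Boolean lattices. Other classes of lattices were taken up in the early 1980s by
Pr\"omel and Voigt~\cite{PV} and by Ne\v set\v ril and R\"odl~\cite{NR84}. The latter paper proves that the class of all
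finite lattices is Ramsey for colorings of points. This leaves the problem of coloring copies of an arbitrary finite lattice.
In current terms, does the class of finite lattices have finite Ramsey degrees, and if so, what is its Ramsey expansion?
In view of~\cite{KPT}, the problem also asks for the universal minimal flow of the automorphism group of the
\emph{random lattice}, the Fra\"\i ss\'e limit of the finite lattices.

The neighboring classes are well understood. Finite posets with linear extensions form a Ramsey class
(see~\cite{NR84}, and~\cite{HK} for the history). Soki\'c~\cite{Sokic} proved the same for finite semilattices, that is,
for embeddings which preserve one of the two operations. Kechris and Soki\'c~\cite{KS} showed that finite distributive
lattices have no Ramsey expansion by linear orders, and Ma\v sulovi\'c~\cite{Mas-lat} extended this negative result to
many other varieties of lattices. None of these results covers the class of all finite lattices, for which, to our
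knowledge, even the finiteness of the Ramsey degrees has remained open. The class has the amalgamation
property~\cite{Jonsson}, but that does not guarantee finite Ramsey degrees~\cite{EHN,BHJN}. The difficulty is that the two
operations feed each other. When many copies of a lattice are glued together, the joins force new comparabilities,
then the meets force further ones, and so on. There is no evident bound on the length of this process, and the general
theorem of Hubi\v cka and Ne\v set\v ril~\cite{HN} requires a bound of this kind.

In this paper we solve the problem. Finite lattices with linear extensions have the Ramsey property and the expansion
property (Theorem~\ref{thm.main}), and so the Ramsey degree of a finite lattice is the number of its linear extensions.
Part of our proof resembles the argument by which Ma\v sulovi\'c and Zucker~\cite{MZ}, generalizing~\cite{NR77}, derive weak
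amalgamation from finite Ramsey degrees: they color a copy of an object according to the extensions in which it sits.
Colorings of this kind give necessary conditions for a Ramsey theorem. We show that for lattices they are the only
obstruction, provided that we record the position of the copy relative to \emph{named} elements of an extension.
We call this record a \emph{bracket}. (Colorings defined by external parameters are studied model-theoretically in~\cite{KLM}.)

In Section~\ref{sec.brackets} we introduce brackets, prove two amalgamation lemmas, and show that colorings which depend
only on the bracket can be made constant (Theorem~\ref{thm.brackets}). Here we reduce to the Graham--Rothschild theorem by
means of lexicographic orders, a device known from posets and related classes~\cite{Mas-pre}.
In Section~\ref{sec.partite} we show that every coloring can be made to depend only on the bracket, for the brackets that
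matter (Theorem~\ref{thm.split}). This uses the partite construction of Ne\v set\v ril and R\"odl~\cite{NR89}, run over a
Hales--Jewett cube as in the clean partite lemma of Reiher and R\"odl~\cite{RR}.
In Section~\ref{sec.main} we combine the two theorems and compute the Ramsey degrees and the universal minimal flow.
We close with a direct application of the criterion of~\cite{MZ}, which shows that for modular lattices the answer is
the opposite one.

\section{Preliminaries}

Apart from the random lattice, all lattices in this paper are finite and nonempty. A \emph{homomorphism} preserves binary
meets and joins, but need not preserve the least element $0$ or the greatest element $1$. A map $u$ from a lattice $L$ to
a poset $P$ is an \emph{embedding} if $x \le y \Leftrightarrow u(x) \le u(y)$, and $u(x \vee y)$ and $u(x \wedge y)$ are the
supremum and the infimum of $u(x), u(y)$ in $P$. If $P$ is a lattice, this is the same as an injective homomorphism.
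Every finite poset is a subposet of a finite lattice, its \emph{Dedekind--MacNeille completion}, in which all of its
existing suprema and infima are preserved. For this and other standard facts about lattices see~\cite{Gratzer}.

Let $\LL$ be the category of lattices and embeddings. An \emph{ordered lattice} is a pair $A^* = (A, \prec)$ where $A$ is
a lattice and $\prec$ is a \emph{linear extension} of $A$, that is, a strict linear order such that $x < y$ implies
$x \prec y$. Let $\LL^*$ be the category of ordered lattices and embeddings that preserve $\prec$, and let
$U : \LL^* \to \LL$ forget the linear order. By $e(A)$ we denote the number of linear extensions of~$A$.

We use the terminology of~\cite{MZ}. For objects $A$, $B$, $C$ of a category $\CC$, the symbol
$C \longrightarrow (B)^A_{k,t}$ means that for every $k$-coloring of $\hom(A, C)$ there is a $w \in \hom(B, C)$ such that
$w \circ \hom(A, B)$ receives at most $t$ colors. We omit $t$ when $t = 1$. The \emph{(small) Ramsey degree} $t_\CC(A)$ is
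the least $t$ such that for all $B$ and $k$ some $C$ satisfies $C \longrightarrow (B)^A_{k,t}$, or $\infty$ if there is
no such $t$. The category has the \emph{Ramsey property} if all the degrees are~$1$, and it is \emph{directed} if any two
objects have morphisms into a common object.

The expansion $U$ is \emph{precompact} and has \emph{unique restrictions}: a lattice has finitely many linear extensions,
and a linear extension pulls back uniquely along an embedding. To say that $U$ is \emph{reasonable} means that for every
embedding $f : A \to B$, every linear extension of $A$ is the pullback of a linear extension of $B$. To say that $U$ has
the \emph{expansion property} means that for every lattice $A$ there is a lattice $B$ such that every expansion $A^*$ of
$A$ embeds into every expansion $B^*$ of~$B$.

We need three known results. A \emph{line} in $\Sigma^n$ is a word $\ell \in (\Sigma \cup \{*\})^n$ in which $*$ occurs,
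and $\ell[\sigma]$ is obtained from $\ell$ by replacing each $*$ with $\sigma \in \Sigma$. A surjection $r : Y \to X$
between finite linear orders is \emph{rigid} if $x < x'$ implies $\min r^{-1}(x) < \min r^{-1}(x')$. Rigid surjections are
closed under composition. We identify $N$ with $\{0 < 1 < \dots < N-1\}$.

\begin{THM}\cite{HJ}\label{thm.HJ}
  For every finite nonempty set $\Sigma$ and every $k$ there is an $n$ such that for every $k$-coloring of $\Sigma^n$ there
  is a line $\ell$ for which $\{\ell[\sigma] : \sigma \in \Sigma\}$ is monochromatic.
\end{THM}

\begin{THM}\cite{GR}\label{thm.GR}
  For all finite nonempty linear orders $X$, $Y$ and every $k$ there is an $N$ such that for every $k$-coloring of the
  rigid surjections $N \to X$ there is a rigid surjection $w : N \to Y$ for which
  $\{r \circ w : r \text{ is a rigid surjection } Y \to X\}$ is monochromatic.
\end{THM}

\begin{THM}\cite[Theorem 3.1, Claim 1]{MZ}\label{thm.MZ}
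  Let $\CC$ be a locally small directed category whose morphisms are mono, and let $t_\CC(A) = k - 1$ be finite. Then among
  any $k$ morphisms $f_i : A \to B_i$, $i < k$, two can be amalgamated: $r \circ f_i = s \circ f_j$ for some $i \ne j$ and
  some morphisms $r$,~$s$.
\end{THM}

\section{Brackets and amalgamation}
\label{sec.brackets}

Let $E$ and $L$ be lattices. An \emph{$E$-bracket on $L$} is a pair $\beta = (\beta^-, \beta^+)$ of maps $L \to E$ such that
$$
  \beta^-(x \wedge y) = \beta^-(x) \wedge \beta^-(y), \qquad
  \beta^+(x \vee y) = \beta^+(x) \vee \beta^+(y), \qquad
  \beta^-(x) \le \beta^+(x)
$$
for all $x, y \in L$. Both maps are then monotone. One should think of two copies of $E$ in an extension of $L$, one
supplying lower bounds and the other upper bounds, and of $\beta^-(x)$ and $\beta^+(x)$ as the best available bounds
for~$x$. The proof of Lemma~\ref{lem.completion} shows that every bracket arises in this way.

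If $f : A \to L$ is an embedding then $\beta \circ f = (\beta^- \circ f, \beta^+ \circ f)$ is an $E$-bracket on $A$. Let
$\LL_E$ be the category whose objects are lattices with an $E$-bracket, and whose morphisms $(A, \alpha) \to (L, \beta)$
are the embeddings $f$ with $\beta \circ f = \alpha$.

Let $f : A \to B$ be an embedding. For $b \le f(1)$ let $\up b$ be the least $a \in A$ with $b \le f(a)$, and for
$b \ge f(0)$ let $\dn b$ be the greatest $a \in A$ with $f(a) \le b$. These exist because $f$ preserves meets and joins.
The \emph{widest extension} $\alpha_f$ of an $E$-bracket $\alpha$ on $A$ is defined by
$$
  \alpha_f^-(b) = \begin{cases} \alpha^-(\dn b), & b \ge f(0),\\ 0, & \text{otherwise,}\end{cases}
  \qquad
  \alpha_f^+(b) = \begin{cases} \alpha^+(\up b), & b \le f(1),\\ 1, & \text{otherwise.}\end{cases}
$$

\begin{LEM}\label{lem.basic}
  $(a)$ The pair $\alpha_f$ is an $E$-bracket on $B$ and $\alpha_f \circ f = \alpha$. Every $E$-bracket $\beta$ on $B$
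  with $\beta \circ f = \alpha$ satisfies $\alpha_f^- \le \beta^-$ and $\beta^+ \le \alpha_f^+$ pointwise.

  $(b)$ For every $E$-bracket $\beta$ on $L$, the set $\{x \in L : \beta^-(x) = \beta^+(x)\}$ is closed under meets and
  joins, and on this set $\beta^+$ preserves both operations.
\end{LEM}
\begin{proof}
  $(a)$ The element $\up{b \vee b'}$ is defined exactly when both $\up b$ and $\up{b'}$ are. In that case it equals
  $\up b \vee \up{b'}$, because $\up b \le a \Leftrightarrow b \le f(a)$. So $\alpha_f^+$ preserves joins, and dually
  $\alpha_f^-$ preserves meets. We have $\dn b \le \up b$ whenever both are defined, whence $\alpha_f^- \le \alpha_f^+$.
  From $\dn{f(a)} = \up{f(a)} = a$ we get $\alpha_f \circ f = \alpha$. The last statement follows from
  $f(\dn b) \le b \le f(\up b)$ and the monotonicity of $\beta^-$ and $\beta^+$.

  $(b)$ If $x$ and $y$ belong to the set then
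  $$
    \beta^-(x \vee y) \ge \beta^-(x) \vee \beta^-(y) = \beta^+(x) \vee \beta^+(y) = \beta^+(x \vee y) \ge \beta^-(x \vee y),
  $$
  so equality holds throughout. The argument for meets is dual.
\end{proof}

The next lemma completes a poset covered by lattices without losing the brackets. It requires nothing more than monotonicity.

\begin{LEM}\label{lem.completion}
  Let $(L_i, \beta_i)$, $i \in I$, be objects of $\LL_E$, and let $u_i : L_i \to P$ be embeddings whose images cover a
  finite nonempty poset $P$. Assume that for all $i, j \in I$, $x \in L_i$ and $y \in L_j$,
  \begin{equation}\label{eq.monotone}
    u_i(x) \le u_j(y) \quad\Longrightarrow\quad \beta_i^-(x) \le \beta_j^-(y) \text{ and } \beta_i^+(x) \le \beta_j^+(y).
  \end{equation}
  Then there is an object $(C, \gamma)$ of $\LL_E$ such that $P$ is a subposet of $C$ and each $u_i$ is a morphism
  $(L_i, \beta_i) \to (C, \gamma)$. If $\beta_i^- = \beta_i^+$ for all $i$, we can arrange that $\gamma^- = \gamma^+$,
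  so that this map is a homomorphism $C \to E$.
\end{LEM}
\begin{proof}
  By~\eqref{eq.monotone}, the formulas $\beta^\pm(u_i(x)) = \beta_i^\pm(x)$ define monotone maps $\beta^- \le \beta^+$ from
  $P$ to $E$. Add to $P$ two disjoint copies $\{\underline d : d \in E\}$ and $\{\overline d : d \in E\}$ of the poset $E$.
  Between the three parts impose only the following comparabilities, where $z \in P$:
  $$
    \underline d \le z \Leftrightarrow d \le \beta^-(z), \qquad
    z \le \overline d \Leftrightarrow \beta^+(z) \le d, \qquad
    \underline c \le \overline d \Leftrightarrow c \le d.
  $$
  Since $\beta^\pm$ are monotone and $\beta^- \le \beta^+$, we obtain a poset $Q$.

  Each $u_i$ is still an embedding into $Q$. Indeed, a new upper bound of $u_i(x)$ and $u_i(y)$ has the form $\overline d$
  with $d \ge \beta_i^+(x) \vee \beta_i^+(y) = \beta_i^+(x \vee y)$, so it lies above $u_i(x \vee y)$. Lower bounds are
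  treated dually. Also, $\overline 1$ is the greatest element of $Q$ and $\overline{c \wedge d}$ is the infimum of
  $\overline c$ and $\overline d$. Dually, $\underline 0$ is the least element and $\underline{c \vee d}$ is the supremum of
  $\underline c$ and~$\underline d$.

  Let $C$ be the Dedekind--MacNeille completion of $Q$. By the previous paragraph, for $z \in C$ we can define
  $$
    \gamma^-(z) = \max\{d \in E : \underline d \le z\}, \qquad \gamma^+(z) = \min\{d \in E : z \le \overline d\}.
  $$
  These maps extend $\beta^\pm$. Since $\gamma^+(z) \le d \Leftrightarrow z \le \overline d$, the map $\gamma^+$ preserves
  joins, and dually $\gamma^-$ preserves meets. Finally, $\underline c \le z \le \overline d$ implies $c \le d$, so
  $\gamma^- \le \gamma^+$.

  If $\beta_i^- = \beta_i^+$ for all $i$, replace $C$ by $\{z : \gamma^-(z) = \gamma^+(z)\}$. This set contains $P$ and is a
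  sublattice by Lemma~\ref{lem.basic}~$(b)$.
\end{proof}

The posets to which we apply this lemma come from the following form of J\'onsson's amalgamation of lattices~\cite{Jonsson}.

\begin{LEM}\label{lem.gluing}
  Let $F$ be a sublattice of $L$, and let $g_i : F \to K$, $i \in I$, be a finite family of embeddings into a lattice $K$.
  There are a finite poset $P$ and embeddings $u_i : L \to P$, $i \in I$, whose images cover $P$, such that:
  \begin{description}
  \item[(G1)] if $s, t \in F$ and $g_i(s) = g_j(t)$ then $u_i(s) = u_j(t)$; and
  \item[(G2)] if $i \ne j$ and $u_i(x) \le u_j(y)$ then there are $s, t \in F$ such that $x \le s$, $g_i(s) \le g_j(t)$
    and $t \le y$.
  \end{description}
\end{LEM}
\begin{proof}
  Let $K'$ be $K$ with a new least and a new greatest element. Then $(g_i, g_i)$ is a $K'$-bracket on $F$. Let $\beta_i$ be
  its widest extension along the inclusion $F \to L$. On $L \times I$ put
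  $$
    (x, i) \le (y, j) \quad\text{if}\quad (i = j \text{ and } x \le y) \quad\text{or}\quad \beta_i^+(x) \le \beta_j^-(y).
  $$
  This relation is reflexive, and it is transitive because $\beta_j^\pm$ are monotone and $\beta_j^- \le \beta_j^+$.
  Let $P$ be the quotient poset of this preorder and let $u_i(x)$ be the class of $(x, i)$. Since
  $\beta_i^-(s) = \beta_i^+(s) = g_i(s)$ for $s \in F$, (G1) holds.

  Suppose that $\beta_i^+(x) \le \beta_j^-(y)$. The left side is not the new least element and the right side is not the new
  greatest element, so both lie in $K$. Hence $s = \up x$ and $t = \dn y$ are defined and $g_i(s) \le g_j(t)$. This
  proves~(G2). For $i = j$ it gives $x \le s \le t \le y$, so $u_i(x) \le u_i(y) \Leftrightarrow x \le y$.

  Finally, let $u_j(y)$ be an upper bound of $u_i(x)$ and $u_i(x')$. If $i = j$ then $x \vee x' \le y$. If $i \ne j$ then
  $\beta_i^+(x \vee x') = \beta_i^+(x) \vee \beta_i^+(x') \le \beta_j^-(y)$. In both cases $u_i(x \vee x') \le u_j(y)$.
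  The argument for meets is dual, so $u_i$ is an embedding.
\end{proof}

An $E$-bracket $\alpha$ on $A$ is \emph{split} if there is a homomorphism $p : E \to A$ such that
$p \circ \alpha^- = p \circ \alpha^+ = \id_A$. We conclude the section with a Ramsey theorem for split brackets.

\begin{THM}\label{thm.brackets}
  Let $A^* = (A, \prec)$ and $B^* = (B, \prec)$ be ordered lattices and let $k \ge 1$. There is a lattice $E$ with a linear
  extension $\lhd$ such that for every $k$-coloring of the split $E$-brackets on $A$ there is an $E$-bracket $\beta$ on $B$
  with the following properties:

  $(a)$ the brackets $\beta \circ f$, $f \in \hom(A^*, B^*)$, are split and have the same color;

  $(b)$ $b \prec b'$ implies $\beta^+(b) \lhd \beta^+(b')$.
\end{THM}
\begin{proof}
  Let $D = A$ if $|A| \ge 2$, and let $D$ be the two-element chain otherwise. Fix a linear extension $\lhd$ of $D$.
  Order the $D$-brackets on an ordered lattice linearly by putting $\delta \sqsubset \varepsilon$ if
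  \begin{itemize}
  \item $\delta^+ \ne \varepsilon^+$, and $\delta^+(x) \rhd \varepsilon^+(x)$ at the $\prec$-greatest $x$ where they differ; or
  \item $\delta^+ = \varepsilon^+$, $\delta^- \ne \varepsilon^-$, and $\delta^-(x) \lhd \varepsilon^-(x)$ at the $\prec$-least
    $x$ where they differ.
  \end{itemize}
  Let $X$ and $Y$ be the sets of all $D$-brackets on $A$ and on $B$, respectively, ordered by~$\sqsubset$.

  \bigskip

  Claim 1. For every $f \in \hom(A^*, B^*)$ the map $r_f : Y \to X : \delta \mapsto \delta \circ f$ is a rigid surjection.

  Proof. By Lemma~\ref{lem.basic}~$(a)$, $r_f$ is onto and the least preimage of $\delta \in X$ is $\delta_f$. So we have to
  show that $\delta \sqsubset \varepsilon$ implies $\delta_f \sqsubset \varepsilon_f$. Assume first that
  $\delta^+ \ne \varepsilon^+$, and let $a$ be the $\prec$-greatest point where they differ. If $\delta_f^+$ and
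  $\varepsilon_f^+$ differ at $b$, then $\up b$ is defined and $\delta^+$ and $\varepsilon^+$ differ at $\up b$. Hence
  $b \preceq f(\up b) \preceq f(a)$. So $f(a)$ is the $\prec$-greatest point where $\delta_f^+$ and $\varepsilon_f^+$ differ,
  and their values there are $\delta^+(a) \rhd \varepsilon^+(a)$. If $\delta^+ = \varepsilon^+$ then
  $\delta_f^+ = \varepsilon_f^+$, and the dual argument applies to $\delta^-$ and $\varepsilon^-$. This proves Claim~1.

  \bigskip

  Claim 2. Let $b \prec b'$ in $B$. There is a $\delta \in Y$ with $\delta^+(b) \ne \delta^+(b')$, and the least such
  $\delta$ satisfies $\delta^+(b) \lhd \delta^+(b')$.

  Proof. Let $\varepsilon^-$ be constantly $0$, and let $\varepsilon^+(x)$ be $0$ for $x \le b$ and $1$ otherwise. Then
  $\varepsilon \in Y$ and $\varepsilon^+(x) = 1$ for all $x \succ b$. In particular $\varepsilon^+(b) \ne \varepsilon^+(b')$.
  Let $\delta$ be least with $\delta^+(b) \ne \delta^+(b')$, and suppose that $\delta^+(b') \lhd \delta^+(b)$. Then
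  $\delta^+(b') \ne 1 = \varepsilon^+(b')$, so the $\prec$-greatest point $x$ where $\delta^+$ and $\varepsilon^+$ differ
  satisfies $x \succ b$. Thus $\varepsilon^+(x) = 1 \rhd \delta^+(x)$ and $\varepsilon \sqsubset \delta$, a contradiction.
  This proves Claim~2.

  \bigskip

  Take $N$ from Theorem~\ref{thm.GR} for $X$, $Y$ and $k$. Let $E = D^N$, and let $\lhd$ also denote the lexicographic order
  of $E$, in which the first differing coordinate decides. An $E$-bracket is the same thing as an $N$-tuple of $D$-brackets,
  so the $E$-brackets on $A$ and on $B$ are the maps $N \to X$ and $N \to Y$. Every surjection $N \to X$ is a split bracket.
  Indeed, if $D = A$ then some coordinate is $(\id_A, \id_A)$ and we let $p$ be the projection to that coordinate, while if
  $|A| = 1$ we let $p$ be constant.

  A $k$-coloring of the split $E$-brackets on $A$ therefore colors all the rigid surjections $N \to X$. Let
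  $\beta : N \to Y$ be the rigid surjection given by Theorem~\ref{thm.GR}. As a map $N \to X$, the restriction of the bracket
  $\beta$ along $f$ is $r_f \circ \beta$, so $(a)$ follows from Claim~1. Let $b \prec b'$. Since $\beta$ is a rigid
  surjection, the first coordinate in which $\beta^+(b)$ and $\beta^+(b')$ differ carries the least bracket $\delta$ of
  Claim~2. This gives~$(b)$.
\end{proof}

\section{Split brackets and the partite construction}
\label{sec.partite}

In this section we show that a lattice with a split bracket has Ramsey degree $1$ in $\LL_E$. Fix a lattice $A$ and a number
of colors $k$.

Let $\Sigma$ be a set of embeddings $A \to F$. A finite family $g_i : F \to K$, $i \in I$, of lattice embeddings is
\emph{Ramsey for $\Sigma$} if for every $k$-coloring of $\hom_\LL(A, K)$ some $g_i \circ \Sigma$ is monochromatic.
This property survives the constructions of Section~\ref{sec.brackets}:
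\begin{description}
\item[(R)] Let $(g_i)_{i \in I}$ be Ramsey for $\Sigma$, let $u_i : L \to P$ be obtained from it by Lemma~\ref{lem.gluing},
  and let $C \supseteq P$ be a lattice such that each $u_i : L \to C$ is an embedding. Then $(u_i)_{i \in I}$ is Ramsey
  for~$\Sigma$.
\end{description}
Indeed, given a coloring $\chi$ of $\hom_\LL(A, C)$, assign to $g_i \circ \sigma$ the color $\chi(u_i \circ \sigma)$.
This is well defined by~(G1), and the other embeddings $A \to K$ may be colored arbitrarily.

A \emph{section} of a homomorphism $\pi : F \to A$ is an embedding $\sigma : A \to F$ with $\pi \circ \sigma = \id_A$.
Let $\Sigma$ be a nonempty set of sections of $\pi$. The set
$$
  F^{[n]} = \{(x_1, \dots, x_n) \in F^n : \pi(x_1) = \dots = \pi(x_n)\}
$$
is a sublattice of $F^n$. We regard a word $(\sigma_1, \dots, \sigma_n) \in \Sigma^n$ as the embedding
$a \mapsto (\sigma_1(a), \dots, \sigma_n(a))$ of $A$ into $F^{[n]}$. We regard a line $\ell$ in $\Sigma^n$ as the map
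$F \to F^{[n]}$ whose $m$-th coordinate is $\id_F$ if $\ell_m = *$, and $\sigma \circ \pi$ if $\ell_m = \sigma$.
The usual partite lemma now reads as follows.

\begin{LEM}\label{lem.partite}
  Every line is an embedding $F \to F^{[n]}$, and for any two lines $\ell(s) \le \ell'(t)$ implies $\pi(s) \le \pi(t)$.
  For some $n$ the family of all lines in $\Sigma^n$ is Ramsey for~$\Sigma$.
\end{LEM}
\begin{proof}
  Each coordinate of $\ell$ is a homomorphism and one of them is the identity. Moreover, $\pi$ sends each coordinate of
  $\ell(s)$ to $\pi(s)$. Since $\ell \circ \sigma = \ell[\sigma]$ for $\sigma \in \Sigma$, the last statement is
  Theorem~\ref{thm.HJ}.
\end{proof}

There are too many comparabilities between different lines for~\eqref{eq.monotone} to hold after gluing. We need a Ramsey
family in which every comparability between different copies of $F$ is accounted for by sections from~$\Sigma$.

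\begin{PROP}\label{prop.clean}
  Let $\Sigma$ be a nonempty set of sections of a homomorphism $\pi : F \to A$. There are a lattice $K$ and a family of
  embeddings $g_i : F \to K$, $i \in I$, which is Ramsey for $\Sigma$ and has the following property: if $i \ne j$ and
  $g_i(s) \le g_j(t)$, then $s \le \sigma(a)$ and $\tau(a) \le t$ for some $a \in A$ and $\sigma, \tau \in \Sigma$.
\end{PROP}
\begin{proof}
  Take $n$ from Lemma~\ref{lem.partite}, let $D = F^{[n]}$, and let $w_1, \dots, w_M : A \to D$ list the words in $\Sigma^n$.
  A \emph{picture} consists of a lattice $K$, a homomorphism $\rho : K \to D$ and a finite family of embeddings
  $g_i : F \to K$, $i \in I$, such that:
  \begin{description}
  \item[(P1)] $\{\rho \circ g_i : i \in I\}$ is the set of all lines in $\Sigma^n$; and
  \item[(P2)] if $i \ne j$ and $g_i(s) \le g_j(t)$, then $\rho(g_i(s)) \le w_m(a) \le \rho(g_j(t))$ for some $m$ and some
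    $a \in A$.
  \end{description}
  We construct pictures $K_0, \dots, K_M$, and write $\rho$ for the homomorphism of each of them.

  To obtain $K_0$, take the disjoint union of copies of $F$, one for each line $\ell$, with no comparabilities between
  different copies. Give the copy indexed by $\ell$ the $D$-bracket $(\ell, \ell)$ and apply Lemma~\ref{lem.completion},
  including its last sentence. Then (P1) holds, and (P2) is vacuous.

  Suppose that $K_{m-1}$ has been constructed, with the family $(g_i)_{i \in I}$. Let $G = \rho^{-1}(w_m(A))$, a sublattice of
  $K_{m-1}$, and let $\pi' : G \to A$ be the homomorphism $w_m^{-1} \circ \rho$. Let $\Sigma_m$ be the set of all sections of
  $\pi'$. These are exactly the embeddings $h : A \to K_{m-1}$ with $\rho \circ h = w_m$. Every word lies on a line, so
  $\Sigma_m$ is nonempty by~(P1). Lemma~\ref{lem.partite} gives a family $\Lambda$ of lines $\lambda : G \to G^{[n']}$ which
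  is Ramsey for $\Sigma_m$. Apply Lemma~\ref{lem.gluing} to $G \subseteq K_{m-1}$ and $\Lambda$ to get embeddings
  $u_\lambda : K_{m-1} \to P$.

  Let $\lambda \ne \mu$ and $u_\lambda(x) \le u_\mu(y)$. By~(G2) there are $s, t \in G$ with $x \le s$,
  $\lambda(s) \le \mu(t)$ and $t \le y$. Then $\pi'(s) \le \pi'(t)$ by Lemma~\ref{lem.partite}, and so
  \begin{equation}\label{eq.through}
    \rho(x) \le \rho(s) = w_m(\pi'(s)) \le w_m(\pi'(t)) = \rho(t) \le \rho(y).
  \end{equation}
  Hence~\eqref{eq.monotone} holds if every copy of $K_{m-1}$ is given the $D$-bracket $(\rho, \rho)$.
  Lemma~\ref{lem.completion} yields a lattice $K_m \supseteq P$ and a homomorphism $\rho : K_m \to D$ such that each
  $u_\lambda$ is an embedding into $K_m$ with $\rho \circ u_\lambda = \rho$. We equip $K_m$ with the family
  $u_\lambda \circ g_i$, $(\lambda, i) \in \Lambda \times I$. Clearly (P1) holds. For two indices with the same $\lambda$,
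  (P2) is inherited from $K_{m-1}$, and for the other pairs it follows from~\eqref{eq.through}. By~(R), the family
  $(u_\lambda)_{\lambda \in \Lambda}$ is Ramsey for~$\Sigma_m$.

  Let us show that the family of $K = K_M$ is Ramsey for $\Sigma$. Let $\chi$ be a $k$-coloring of $\hom_\LL(A, K_M)$.
  For $m = M, M-1, \dots, 1$ in turn, choose $v_m : K_{m-1} \to K_m$ among the maps $u_\lambda$ of the $m$-th step so that
  $\chi$ takes a single value $c_m$ on $v_M \circ \dots \circ v_m \circ \Sigma_m$. Put $v = v_M \circ \dots \circ v_1$. Since
  all the $v_m$ commute with $\rho$, every embedding $h : A \to K_0$ with $\rho \circ h = w_m$ satisfies
  $\chi(v \circ h) = c_m$. Color the word $w_m$ by $c_m$. By the choice of $n$, there is a line $\ell$ for which
  $\ell \circ \Sigma$ is monochromatic. Let $g$ be the member of the family of $K_0$ indexed by $\ell$. Then $v \circ g$
  belongs to the family of $K_M$, and $\chi$ is constant on $v \circ g \circ \Sigma$.

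  Finally, let $g_i(s) \le g_j(t)$ in $K_M$ with $i \ne j$. By (P1) and (P2) there are lines $\ell$, $\ell'$, a word $w_m$
  and an $a \in A$ with $\ell(s) \le w_m(a) \le \ell'(t)$. In a coordinate where $\ell$ has $*$, the first inequality reads
  $s \le \sigma(a)$ with $\sigma \in \Sigma$. In a coordinate where $\ell'$ has $*$, the second one reads $\tau(a) \le t$
  with $\tau \in \Sigma$.
\end{proof}

\begin{THM}\label{thm.split}
  Let $\alpha$ be a split $E$-bracket on $A$. For every object $(L, \beta)$ of $\LL_E$ there is an object $(C, \gamma)$ of
  $\LL_E$ such that $(C, \gamma) \longrightarrow ((L, \beta))^{(A, \alpha)}_k$.
\end{THM}
\begin{proof}
  Let $\Sigma = \hom((A, \alpha), (L, \beta))$. We may assume that $\Sigma$ is nonempty. Let $p : E \to A$ be a homomorphism
  with $p \circ \alpha^- = p \circ \alpha^+ = \id_A$, and put
  $$
    F = \{x \in L : p(\beta^-(x)) = p(\beta^+(x))\}.
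  $$
  This set contains $\sigma(A)$ for every $\sigma \in \Sigma$. By Lemma~\ref{lem.basic}~$(b)$, applied to the $A$-bracket
  $(p \circ \beta^-, p \circ \beta^+)$, it is a sublattice of $L$ and $p \circ \beta^+$ restricts to a homomorphism
  $\pi : F \to A$. Every $\sigma \in \Sigma$ is a section of $\pi$. Take the family $(g_i)_{i \in I}$ from
  Proposition~\ref{prop.clean}, and let $u_i : L \to P$ be obtained from it by Lemma~\ref{lem.gluing}.

  We check~\eqref{eq.monotone} with $\beta_i = \beta$ for all $i$. Let $u_i(x) \le u_j(y)$. If $i = j$ then $x \le y$ and
  there is nothing to prove. If $i \ne j$, then (G2) and Proposition~\ref{prop.clean} give $a \in A$ and
  $\sigma, \tau \in \Sigma$ with $x \le \sigma(a)$ and $\tau(a) \le y$. For either sign we obtain
  $$
    \beta^\pm(x) \le \beta^\pm(\sigma(a)) = \alpha^\pm(a) = \beta^\pm(\tau(a)) \le \beta^\pm(y).
  $$
  So Lemma~\ref{lem.completion} provides $(C, \gamma)$ such that every $u_i$ is a morphism $(L, \beta) \to (C, \gamma)$.
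  By~(R), the family $(u_i)_{i \in I}$ is Ramsey for $\Sigma$, which proves the theorem.
\end{proof}

\section{The Main Result}
\label{sec.main}

It remains to put Theorems~\ref{thm.brackets} and~\ref{thm.split} together. The linear order of the Ramsey witness will be
read off from its bracket.

\begin{THM}\label{thm.main}
  The category $\LL^*$ of finite lattices with linear extensions has the Ramsey property. Moreover, $U : \LL^* \to \LL$ is
  reasonable and has the expansion property, so it is a Ramsey expansion of the category of finite lattices.
\end{THM}
\begin{proof}
  Step 1. We prove the Ramsey property. Given $A^*$, $B^*$ and $k$, take $E$ and $\lhd$ from Theorem~\ref{thm.brackets}.
  Apply Lemma~\ref{lem.completion} to a disjoint union of copies of $B$, one for each $E$-bracket $\beta$ on $B$. This gives
  an object $(C_0, \gamma_0)$ of $\LL_E$ into which every $(B, \beta)$ embeds. Let $\alpha_1, \dots, \alpha_m$ list the split
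  $E$-brackets on $A$, and use Theorem~\ref{thm.split} to choose
  $$
    (C_j, \gamma_j) \longrightarrow ((C_{j-1}, \gamma_{j-1}))^{(A, \alpha_j)}_k, \qquad 1 \le j \le m.
  $$
  Let $(C, \gamma) = (C_m, \gamma_m)$. For $x, y \in C$ put $x \prec y$ if $\gamma^+(x) \lhd \gamma^+(y)$, and break ties
  according to a fixed linear extension of $C$. Since $\gamma^+$ is monotone, $C^* = (C, \prec)$ is an ordered lattice.
  We claim that $C^* \longrightarrow (B^*)^{A^*}_k$.

  Take a $k$-coloring $\chi$ of $\hom(A^*, C^*)$ and extend it arbitrarily to $\hom_\LL(A, C)$. Using the arrows above for
  $j = m, m-1, \dots, 1$ in turn, we find a morphism $w : (C_0, \gamma_0) \to (C, \gamma)$ and colors $c_1, \dots, c_m$ such
  that $\chi(w \circ h) = c_j$ for every morphism $h : (A, \alpha_j) \to (C_0, \gamma_0)$. Color $\alpha_j$ by $c_j$, let
  $\beta$ be the bracket given by Theorem~\ref{thm.brackets}, and choose a morphism $v : (B, \beta) \to (C_0, \gamma_0)$.
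  We have $\gamma^+ \circ w \circ v = \beta^+$, so $w \circ v$ preserves $\prec$ by Theorem~\ref{thm.brackets}~$(b)$.
  For $f \in \hom(A^*, B^*)$ the map $v \circ f$ is a morphism $(A, \beta \circ f) \to (C_0, \gamma_0)$. Hence
  $\chi(w \circ v \circ f)$ is the color of the split bracket $\beta \circ f$, which does not depend on $f$ by
  Theorem~\ref{thm.brackets}~$(a)$.

  \medskip

  Step 2. To see that $U$ is reasonable, let $f : A \to B$ be an embedding and let $\prec$ be a linear extension of $A$.
  Order the elements $b \in B$ according to the position of $\up b$ in $\prec$, put those with $\up b$ undefined last, and
  break ties according to a fixed linear extension of $B$. This is a linear extension of $B$ whose pullback is~$\prec$.

  \medskip

  Step 3. The expansion property follows by the standard Sierpi\'nski coloring. Let $A$ be a lattice. Consider the pentagon
  $\{0, x, y, z, 1\}$, in which $x < z$ and $y$ is incomparable with both, ordered by $0 \prec x \prec y \prec z \prec 1$.
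  Let $B^*$ be the ordinal sum of this ordered lattice and of all the expansions of $A$. Let $S^*$ be the square
  $\{0, a, b, 1\}$ with $a \prec b$ incomparable. By Step~1 there is a $C^* = (C, \prec)$ with
  $C^* \longrightarrow (B^*)^{S^*}_2$.

  Let $\prec'$ be any linear extension of $C$. Color $f \in \hom(S^*, C^*)$ according to whether $f(a) \prec' f(b)$, and take
  a monochromatic copy of $B^*$. Any two incomparable elements generate a copy of $S^*$. So on our copy of $B^*$ the order
  $\prec'$ either agrees with $\prec$ on all incomparable pairs, or disagrees on all of them. The second alternative gives
  $z \prec' y \prec' x$, contrary to $x < z$. Therefore $B^*$, and with it every expansion of $A$, embeds into $(C, \prec')$.
\end{proof}

The theorem determines all the Ramsey degrees of finite lattices. By the theorem of Pudl\'ak and T\r{u}ma~\cite{PT} that
every finite lattice embeds into a finite partition lattice, the witnesses below can be taken to be partition lattices.

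\begin{COR}\label{cor.degrees}
  Let $A$ be a finite lattice.

  $(a)$ $t_\LL(A) = e(A)$. If sublattices isomorphic to $A$ are colored instead of embeddings, the degree is
  $e(A)/|\Aut(A)|$.

  $(b)$ The class of finite lattices is Ramsey for colorings of sublattices isomorphic to $A$ if and only if $A$ is an
  ordinal sum of antichains.
\end{COR}
\begin{proof}
  $(a)$ Given $B$, fix an expansion $B^*$. Every embedding $A \to B$ is a morphism $A^* \to B^*$ for exactly one expansion
  $A^*$ of $A$. Applying the Ramsey property once for each expansion gives $t_\LL(A) \le e(A)$. Conversely, let $B$ witness
  the expansion property for $A$. For any lattice $C$, fix a linear extension of $C$ and color each embedding $A \to C$ by
  the pullback of that order. Then every copy of $B$ receives all $e(A)$ colors. For sublattices the same two arguments
  count the isomorphism types of expansions of $A$. There are $e(A)/|\Aut(A)|$ of them, because $\Aut(A)$ acts freely on the
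  linear extensions.

  $(b)$ By $(a)$, we have to decide when $\Aut(A)$ is transitive on the linear extensions. For an ordinal sum of antichains
  it is. Conversely, assume transitivity. Some linear extension lists $A$ in order of height, hence all of them do. Two
  incomparable elements can be listed in either order, so they have the same height. Thus $A$ is the ordinal sum of its
  height levels.
\end{proof}

For the dynamical consequence we use the following result~\cite[Theorems 4.8 and 7.5]{KPT}. Let a Fra\"\i ss\'e class with
limit $\mathcal F$ have a reasonable expansion by linear orders which is a Fra\"\i ss\'e class with the Ramsey property and
the expansion property. Then the limit of the expanded class has an extremely amenable automorphism group, and the
universal minimal flow of $\Aut(\mathcal F)$ is the space of those linear orders of $\mathcal F$ whose restrictions to finite
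substructures belong to the expanded class.

\begin{COR}
  The universal minimal flow of the automorphism group of the random lattice is the space of all linear extensions of the
  random lattice. In particular, it is metrizable. The automorphism group of the Fra\"\i ss\'e limit of the ordered
  lattices is extremely amenable.
\end{COR}
\begin{proof}
  The class $\LL^*$ is closed under substructures, and ordinal sums show that it is directed. It has amalgamation by
  Theorem~\ref{thm.main} and Theorem~\ref{thm.MZ} with $k = 2$. So it is a Fra\"\i ss\'e class, and the result quoted above
  applies.
\end{proof}

Finally, we show that among modular lattices the colorings by extensions already obstruct finite Ramsey degrees.
We use two classical facts~\cite[Chapter V]{Gratzer}. In a finite modular lattice, the interval below the join of all atoms
is complemented, and each of its elements is a join of atoms. A finite complemented modular lattice is a direct product of
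simple ones, and a simple one of length at least $4$ is the subspace lattice of a vector space over a finite field.

\begin{PROP}
  In the category of finite modular lattices and embeddings, the two-element chain has infinite Ramsey degree.
\end{PROP}
\begin{proof}
  Direct products show that the category is directed. For a prime $p$ let $S_p$ be the subspace lattice of $\FF_p^4$, and
  let $f_p$ map the two-element chain onto $\{0, 1\} \subseteq S_p$. By Theorem~\ref{thm.MZ} it suffices to show that $f_p$
  and $f_q$ cannot be amalgamated for $p \ne q$. Suppose they can. Passing to an interval, we may assume that $S_p$ and $S_q$
  are sublattices of a finite modular lattice $M$, and that both contain its $0$ and~$1$.

  Let $s$ be the join of the atoms of $M$. We claim that $x \mapsto x \wedge s$ is a homomorphism on $S_p$ and on $S_q$.
  These lattices are relatively complemented, so it is enough to check joins $x \vee y$ with $x \wedge y = 0$. If
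  $z \le x \vee y$ is an atom then, by modularity, $x \wedge (y \vee z)$ and $y \wedge (x \vee z)$ have height at most $1$,
  and their join is $(x \vee y) \wedge (y \vee z) \wedge (x \vee z) \ge z$. Hence $z \le (x \wedge s) \vee (y \wedge s)$,
  which proves the claim.

  Compose this map with the projection of $[0, s]$ onto a simple factor. The resulting homomorphisms preserve $0$ and $1$,
  so they are injective on the simple lattices $S_p$ and $S_q$. The factor therefore has length at least $4$, and is the
  subspace lattice of a vector space over a finite field~$\FF$.

  Write $[i, j, l]$ for the image of the span of $(i, j, l, 0) \in \FF_p^4$. The subspaces $[1,0,0]$, $[0,1,0]$, $[0,0,1]$ are
  independent, and $[1,0,1]$ and $[0,1,1]$ are graphs of isomorphisms between them. So we can identify their sum with $W^3$,
  where $W \ne 0$, in such a way that $[i,j,l] = \{(iw, jw, lw) : w \in W\}$ for these five triples. The von Staudt identity
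  $$
    [1, m+1, 0] = \Big(\big(([1,m,0] \vee [0,1,1]) \wedge ([1,0,1] \vee [0,1,0])\big) \vee [0,0,1]\Big)
                  \wedge \big([1,0,0] \vee [0,1,0]\big)
  $$
  gives, by induction on $m$, that $[1, m, 0] = \{(w, mw, 0) : w \in W\}$. As $[1, p, 0] = [1, 0, 0]$, the field $\FF$ has
  characteristic $p$. By symmetry it has characteristic $q$, a contradiction.
\end{proof}

\end{document}
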